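\documentclass[a4paper]{article}
\usepackage[left=2.3cm,right=2.3cm,top=2.9cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec,hyperref}
\titleformat{\subsection}[runin]{\normalfont\large\bfseries}{\thesubsection}{1em}{}
\numberwithin{equation}{section}
\setlist{leftmargin=*,itemsep=0em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumptions}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fA}{\mathfrak{A}}
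\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\tp}{\mathrm{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Fluctuations and edge modes of Laughlin droplets in a general potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ electrons at filling $1/3$ in a smooth confining potential of arbitrary shape. The potential energy is minimised over the zero modes of Haldane's pseudopotential, so the ground state is strongly correlated and, in general, not explicit. We prove a central limit theorem for its smooth linear statistics, outside a set of potentials of vanishing measure. The variance is one third of the free-fermion variance: a Dirichlet energy in the bulk, plus an $H^{1/2}$ seminorm in the angle variable of the Hamiltonian flow on the edge. For every regular potential, we prove that the projected density evolves as Wen's free chiral boson, up to an independent conserved variable. The same results hold at any filling $1/m$, $m$ odd, at which the pseudopotential is gapped.
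\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{General setting.}
Equip $\C$ with the measure $\dd\bg=\pi^{-1}\dd^2z$. The \emph{lowest Landau level} $\cB_N\subset L^2(\C,\bg)$ consists of the functions $g(z)e^{-N|z|^2/2}$ with $g$ entire, and $P_N$ is the orthogonal projection onto it. A state of $N$ electrons is a unit vector $\Psi\in\bigwedge^N\cB_N$. The density $|\Psi|^2$ defines a point process, which we probe with the \emph{linear statistics}
\[
\X(f)=f(z_1)+\dots+f(z_N).
\]

Without interactions, the ground state in a potential $V$ is the Slater determinant of the first $N$ eigenfunctions of $P_NVP_N$. Deleporte and Lambert \cite{DL} proved that the linear statistics of this determinantal process are asymptotically Gaussian when the edge of the droplet is connected. The edge part of the variance is governed by the Hamiltonian flow of $V$, as predicted in \cite{OLMSE}.

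That model describes the integer quantum Hall effect. The same picture is expected for \emph{fractional} quantum Hall droplets \cite{MOLES}, where it amounts to Wen's chiral Luttinger liquid \cite{Wen} on an edge of arbitrary shape. The purpose of this article is to derive it from the microscopic model.

\subsection{Laughlin state.}
Fix an odd integer $m\ge1$. The \emph{Laughlin space} at filling $1/m$ is
\[
\cL_N=\Big\{F(z_1,\dots,z_N)\prod_{i<j}(z_i-z_j)^m\,e^{-N\sum_i|z_i|^2/2}\in L^2(\C^N)\;;\ F\text{ entire and symmetric}\Big\}.
\]
Constant $F$ gives Laughlin's wavefunction \cite{Laughlin}, whose square modulus is the Coulomb gas at $\beta=2m$. The other elements carry quasi-holes and edge excitations.

Let $p_\ell$ be the projection of $\cB_N\otimes\cB_N$ onto relative angular momentum $\ell$. Then $\cL_N$ is the kernel, in $\bigwedge^N\cB_N$, of Haldane's \emph{pseudopotential} \cite{Haldane}
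\[
W=\sum_{i<j}\ \sum_{\ell<m,\ \ell\text{ odd}}(p_\ell)_{ij}.
\]
We use the following gap property: there is $\kappa>0$ such that, for all $N$,
\begin{equation}\label{gap}
W^2\ge\kappa W\qquad\text{on }{\textstyle\bigwedge^N}\cB_N .
\end{equation}
It is trivial for $m=1$, where $W=0$. For $m=3$ it was a long-standing conjecture and is now a theorem. The inequality was proved on large spheres in \cite{OpenAI}; see also \cite{SK}. The planar statement \eqref{gap}, with $\kappa=1/5$, is contained in \cite[Corollary 1.3]{Gao}. Our results are therefore unconditional for $m\in\{1,3\}$.

\subsection{Point processes associated with Toeplitz operators on the Laughlin space.}
Let $\Pi_N$ be the orthogonal projection from $L^2(\C^N)$ onto $\cL_N$, and define on $\cL_N$
\[
T(f)=\Pi_N\X(f)\Pi_N,\qquad H_N=T(V).
\]
The operator $H_N$ describes electrons in the potential $V$ when the magnetic field and the repulsion are the dominant energy scales. It is the model studied in \cite{LRY,RY}. For $m=1$ it is the free-fermion Hamiltonian of \cite{DL}.

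\begin{assumption}\label{ass}
The integer $m$ is odd and satisfies \eqref{gap}, for instance $m=3$. The potential $V:\C\to\R$ satisfies:
\begin{itemize}
\item[a)] $V-c|z|^2\in C_c^\infty(\C)$ for some $c>0$;
\item[b)] there is $\mu\in\R$ such that $\bg(\{V<\mu\})=m$ and $\nabla V\ne0$ on $\{V=\mu\}$.
\end{itemize}
\end{assumption}

These assumptions are in force throughout. Condition a) only prescribes $V$ near infinity. The operator $T(|z|^2)$ equals $1+L/N$, where $L$ is the total degree, so $H_N$ has compact resolvent. In b), the area $m$ is the one filled by $N$ particles at density $N/m$. The level set $\{V=\mu\}$ need not be connected. We use the following objects.

\begin{itemize}
\item $E_N\le E_N'$ are the two lowest eigenvalues of $H_N$, counted with multiplicity, and $K=N(H_N-E_N)\ge0$.
\item $\Psi=\Psi_N$ is any normalised ground state of $H_N$. We write $\la A\ra=\la\Psi,A\Psi\ra$, and $\E$, $\Var$ refer to $|\Psi|^2$.
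\item The \emph{droplet} is $\cD=\{V<\mu\}$. Its \emph{edge} $\partial\cD$ is a union of disjoint smooth Jordan curves $\Gamma_1,\dots,\Gamma_J$.
\item The Poisson bracket is $\{g,f\}=\frac12(\partial_xg\,\partial_yf-\partial_yg\,\partial_xf)$, and $\dot f=\{V,f\}$. This flow runs along $\Gamma_j$, with $\cD$ on its left, at the frequency $\omega_j=\pi\big(\oint_{\Gamma_j}|\nabla V|^{-1}\dd\ell\big)^{-1}$.
\item The \emph{angle variable} $\theta\in\R/2\pi\Z$ on $\Gamma_j$ is defined, up to a shift, by $\dot f=\omega_j\partial_\theta f$. We set $\widehat f_{j,k}=\frac1{2\pi}\int_{\Gamma_j}fe^{-ik\theta}\dd\theta$, and $f^t(\theta)=f(\theta+\omega_jt)$ on $\Gamma_j$.
\end{itemize}

\subsection{Fluctuation results.}
To leading order, the electrons fill the droplet uniformly. This is essentially known \cite{LRY,RY}. We need it for all states of low energy, and we deduce this version from \cite{RY} in Section~\ref{sec:LLN}.

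\begin{proposition}\label{prop:LLN}
Let $\Phi_N\in\cL_N$ be unit vectors with $\la\Phi_N,H_N\Phi_N\ra\le E_N+o(N)$. For every $h\in C_c^\infty(\C)$,
\[
N^{-1}\la\Phi_N,T(h)\Phi_N\ra\to\varrho(h):=\frac1m\int_\cD h\,\dd\bg .
\]
\end{proposition}

For real $f$, define\footnote{The constant in $\Sigma^2$ is the one of \cite{RV}, namely $\frac1{4\pi}$ in front of Lebesgue measure. It is half the constant printed in \cite{DL}. It can be checked on $V=|z|^2$ and $f=\operatorname{Re}z$, for which the variance is exactly $1/2$.}
\[
\Sigma(f)=\Sigma^1(f)+\Sigma^2(f),\qquad
\Sigma^1(f)=\sum_{j=1}^J\sum_{k\ge1}k|\widehat f_{j,k}|^2,\qquad
\Sigma^2(f)=\frac14\int_\cD|\nabla f|^2\dd\bg .
\]
Let $\Delta_N(V;f)$ be the maximum, over all ground states of $H_N$, of the Wasserstein-$2$ distance between the law of $\X(f)-\E\X(f)$ and the centred Gaussian law of variance $\Sigma(f)/m$. Thus $\Delta_N(V;f)\to0$ means that, with $\mathcal G$ a standard real Gaussian variable,
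\begin{equation}\label{CLT}
\X(f)-\E\X(f)\ \Longrightarrow\ \sqrt{\Sigma(f)/m}\;\mathcal G
\qquad\text{and}\qquad
\Var\X(f)\to\Sigma(f)/m .
\end{equation}
Our main result is that \eqref{CLT} holds for most potentials.

\begin{theorem}\label{thm:CLT}
Let $f\in C_c^\infty(\C,\R)$.
\begin{itemize}
\item[(i)] Let $I$ be a compact interval such that $V+uf$ satisfies Assumptions~\ref{ass} for all $u\in I$; any small interval around $0$ will do. For every $\delta>0$,
\[
\operatorname{Leb}\{u\in I\,;\ \Delta_N(V+uf;f)>\delta\}\to0\qquad\text{as }N\to\infty .
\]
\item[(ii)] For $V$ itself, \eqref{CLT} holds along any sequence of $N$ on which $N(E_N'-E_N)$ is bounded away from $0$.
\end{itemize}
\end{theorem}

In (i), the droplet, the flow and $\Sigma$ are those of $V+uf$. Some exceptions are unavoidable, already for $m=1$; see Remark~\ref{rk:res}. The next theorem has no exceptional set, and it describes the only possible obstruction to \eqref{CLT}.

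\begin{theorem}\label{thm:all}
There are linear maps $f\mapsto Y(f)=Y_N(f)$, from $C_c^\infty(\C,\R)$ to bounded self-adjoint operators on $\cL_N$, such that $\la Y(f)\ra=\E\X(f)$ and, for every sequence of ground states,
\begin{align}
\E\big[e^{i\X(f)}\big]&=e^{-\Sigma(f)/2m}\,\big\la e^{iY(f)}\big\ra+o(1),\label{all1}\\
\Var\X(f)&=\Sigma(f)/m+\big\|\big(Y(f)-\la Y(f)\ra\big)\Psi\big\|^2+o(1),\label{all2}\\
\|K^{1/2}Y(f)\Psi\|&=o(1).\label{all3}
\end{align}
\end{theorem}

So $\X(f)$ is always asymptotic in law to the predicted Gaussian variable plus an independent one. By \eqref{all3}, the latter can only fluctuate through states of energy $E_N+o(1/N)$.

We turn to the dynamics. The \emph{chiral Luttinger liquid} on $\partial\cD$ is the Fock representation of bosonic operators $b_{j,k}$, $1\le j\le J$, $k\ge1$, with vacuum $\Omega$, and with Hamiltonian and field
\[
\mathsf H=\sum_{j,k}k\omega_j\,b_{j,k}^*b_{j,k},\qquad
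\varphi(f)=\sum_{j,k}\sqrt{k/m}\,\big(\widehat f_{j,k}\,b^*_{j,k}+\widehat f_{j,-k}\,b_{j,k}\big).
\]
It satisfies $e^{it\mathsf H}\varphi(f)e^{-it\mathsf H}=\varphi(f^t)$. On the microscopic side, we let $\alpha_t(A)=e^{itK}Ae^{-itK}$.

\begin{theorem}\label{thm:dyn}
The following holds for every $V$ satisfying Assumptions~\ref{ass} and every sequence of ground states.
\begin{itemize}
\item[(i)] For $f_1,\dots,f_n\in C_c^\infty(\C,\R)$ and $t_1,\dots,t_n\in\R$,
\[
\Big\la\prod_{l=1}^n\alpha_{t_l}\big(e^{iT(f_l)}\big)\Big\ra
=\Big\la\Omega,\prod_{l=1}^ne^{i\varphi(f_l^{t_l})}\Omega\Big\ra\;\big\la e^{iY(f_1+\dots+f_n)}\big\ra+o(1).
\]
\item[(ii)] For $f\in C_c^\infty(\C,\R)$, let $\mathsf S_N$ be the spectral measure of $K$ in the vector $T(f)\Psi$ (the dynamical structure factor). Then, weakly as finite measures,
\[
\lambda\,\mathsf S_N(\dd\lambda)\to\frac1m\sum_{j=1}^J\sum_{k\ge1}\omega_jk^2|\widehat f_{j,k}|^2\,\delta_{k\omega_j}.
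\]
\item[(iii)] If $\lambda$ is an eigenvalue of $\mathsf H$ with multiplicity $d$, then $H_N$ has at least $d$ eigenvalues of the form $E_N+\lambda/N+o(1/N)$.
\end{itemize}
\end{theorem}

Part (ii) determines the absorption spectrum of the droplet. For a connected edge, (iii) gives at least $p(n)$ levels near $E_N+n\omega_1/N$, where $p(n)$ is the number of partitions of $n$.

\begin{remark}\label{rk:res}
Take $m=1$, $N$ odd, and an even potential whose droplet has two components exchanged by $z\mapsto-z$. Let $f$ be odd and equal to $\pm1$ near these components, so that $\Sigma(f)=0$. In a ground state of definite parity, $\E\X(f)=0$. With probability tending to one all particles lie near $\cD$ \cite[Section 2]{DL}, and then $\X(f)$ is an odd integer. Hence \eqref{CLT} fails.

When the edge is connected, we expect that Theorem~\ref{thm:CLT} has no exceptions and that the count in Theorem~\ref{thm:dyn}\,(iii) is exact. We prove neither statement. We also obtain characteristic functions and variances, whereas \cite{DL} treats the Laplace transform.
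\end{remark}

\subsection{Related central limit theorems.}
For $m=1$, the variance $\Sigma$ first appeared for the Ginibre ensemble \cite{RV}, and \cite{DL} treats general potentials with a connected edge. That proof compares a Fredholm determinant with a Toeplitz determinant, using semiclassical asymptotics of one-particle eigenfunctions. Neither ingredient is available for $m\ge3$.

For the harmonic potential, the ground state is Laughlin's wavefunction, and \eqref{CLT} is the central limit theorem for the Coulomb gas \cite{LS}; see also \cite{BBNY}, and \cite{AHM} for $\beta=2$. These results do not determine the fluctuations in other traps. Indeed, the edge variance of a Coulomb gas is computed in the conformal angle of $\partial\cD$, which generally differs from $\theta$. This failure of the plasma analogy is the subject of \cite{MOLES}, where the law in the variable $\theta$ is stated as an expectation for fractional droplets. For a general potential, the rigorous results on $H_N$ that we know of concern the leading order of the energy and of the density \cite{LRY,RY}.

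The edge theory is due to Wen \cite{Wen}, and its relation with area-preserving deformations goes back to \cite{CTZ,IKS}. For rotation-invariant Laughlin droplets it is supported by \cite{DRR}, which assumes screening, and by numerics \cite{NC}. Luttinger behaviour has been proved for weakly interacting lattice fermions with integer Hall conductance \cite{AMP,MP}. We are not aware of an earlier derivation for a fractional droplet in a general potential.

\subsection{Proof strategy and techniques.}
We never construct the ground state. The proof uses commutators and the inequality $K\ge0$, in three steps.

\begin{itemize}
\item[1.] In Section~\ref{sec:dec}, we obtain a Berezin--Toeplitz calculus on $\cL_N$:
\[
iN[T(g),T(f)]=T(\{g,f\})+R .
\]
The remainder $R$ is of order one, like the fluctuations that we want to compute, so it cannot be neglected. We show that it is a spatial average of quasi-local operators. The tools are a Lieb--Robinson bound \cite{LR,NSY} and the spectral filter of Hastings and Wen \cite{HW}, applied to densities in the spirit of \cite{BBDF}. The gap is used only in this step.

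\item[2.] In Section~\ref{sec:edge}, we show that an observable is conserved on low-energy states as soon as its double commutator with $K$ is small. This is an operator form of the sum rule behind the single-mode approximation \cite{GMP}. It applies to $R$, and to $T(f)$ when $f$ is locally constant on the edge. Differentiating once more in time therefore removes the unknown remainder, and the \emph{currents} $i[K,T(f)]$ obey a closed transport equation along $\partial\cD$. Since $K\ge0$, their negative frequencies annihilate $\Psi$. This forces Gaussian statistics, with variance $\Sigma^1/m$.

\item[3.] In Section~\ref{sec:bulk}, we compare $\X(f)$ with $T(f)$, which produces $\Sigma^2/m$. Finally, a conserved variable that fluctuates makes the static susceptibility diverge. By a standard concavity argument, this can only happen for few values of $u$ (Section~\ref{sec:end}).
\end{itemize}

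\subsection{Notations.}
Operators depend on $N$, test functions do not, and limits are taken as $N\to\infty$. We write $\Pi=\Pi_N$ and $\eps=N^{-1/2}$. The norm $\|\cdot\|$ of an operator is the operator norm. For $x\in\C$, $\la x\ra=1+|x|$ and $D(x,r)$ is the open disc of radius $r$. Constants $C$, $C_p$, $c'>0$ do not depend on $N$. A linear space such as $\fE$ or $\fM$ below consists of sequences of operators, so that $A\in N^{-1}\fM$ means $(NA)_{N\ge1}\in\fM$.

\section{Decoupling the Laughlin space from the gapped excitations}\label{sec:dec}

\subsection{Basic estimates.}
In this section lengths are measured in units of $\eps$. This dilation turns $\cB_N$ into $\cB_1$, and a test function $f$ into $f_\eps=f(\eps\,\cdot)$. Let
\[
\phi_x(z)=P_1(z,x)=e^{z\bar x-|z|^2/2-|x|^2/2},\qquad |\phi_x(z)|=e^{-|z-x|^2/2},\qquad \|\phi_x\|=1 .
\]
We work on $\bigwedge^NL^2(\C,\bg)$, and extend $p_\ell$ by zero outside $\cB_1\otimes\cB_1$. Let $a(\psi)$ be the annihilation operators, so that $\|a(\psi)\|\le\|\psi\|$. Put $a_x=a(\phi_x)$, $n_x=a_x^*a_x$, and
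\[
\tp(f)=P_1f_\eps P_1=\int f_\eps(x)|\phi_x\ra\la\phi_x|\,\dd\bg(x),\qquad
S(f)=\sum_{i=1}^N\tp(f)_i=\int f_\eps(x)\,n_x\,\dd\bg(x).
\]
Then $T(f)=\Pi S(f)\Pi$. Operators commuting with $S(1)$ preserve $\bigwedge^N\cB_1=\ker(S(1)-N)$.

We start with the usual composition formula, with a localised remainder.

\begin{lemma}\label{lem:comp}
Let $f,g$ be smooth, with all derivatives polynomially bounded, and suppose that one of them has compact support. Then
\[
\tp(g)\tp(f)=\tp\big(gf-N^{-1}\partial g\,\bar\partial f\big)+N^{-2}\iint\rho(x,y)|\phi_x\ra\la\phi_y|\,\dd\bg(x)\dd\bg(y),
\]
where $|\rho(x,y)|\le C_p\la\eps x\ra^{-p}e^{-|x-y|^2/4}$ for all $p$. In particular, the last term is $O(N^{-2})$ in norm.
\end{lemma}

\begin{proof}
For polynomials $U,U'$ and $\psi=Ue^{-|\cdot|^2/2}$, $\psi'=U'e^{-|\cdot|^2/2}$,
\[
\la\psi',\tp(g)\tp(f)\psi\ra=\iint\overline{\psi'(x)}\,g_\eps(x)P_1(x,y)f_\eps(y)\psi(y)\,\dd\bg(x)\dd\bg(y).
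\]
Expand $f_\eps(y)$ around $x$ to third order. The Taylor remainder contributes a kernel of the stated form, since $\la\eps x\ra\le C\la x-y\ra$ wherever it does not vanish. Multiplication by $\bar y$ followed by $P_1$ acts on $U$ as $\partial$. Hence
\[
\int P_1(x,y)(y-x)^a(\bar y-\bar x)^b\psi(y)\,\dd\bg(y)=\frac{b!}{(b-a)!}\,e^{|x|^2/2}\,\partial^{b-a}\big(Ue^{-|x|^2}\big)
\]
if $a\le b$, and the integral vanishes otherwise. After integration by parts in $x$, the Taylor polynomial gives the Toeplitz operator with symbol
\[
\sum_{a\le b,\ a+b\le3}\frac{(-\partial)^{b-a}\big(g_\eps\,\partial^a\bar\partial^bf_\eps\big)}{a!\,(b-a)!}.
\]
The terms with $b\le1$ add up to $(gf-\eps^2\partial g\bar\partial f)_\eps$. Each other term has at least four derivatives, so it is $O(\eps^4)$ and supported in $\{|\eps x|\le C\}$. A Toeplitz operator with symbol $h$ corresponds to the kernel $h(x)P_1(x,y)$, so these terms can be put in $\rho$. The norm bound is Schur's test.
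\end{proof}

For $Z\subset\C$, let $\fA(Z)$ be the unital $C^*$-algebra generated by the operators $a^*(\psi)a(\psi')$ with $\psi,\psi'\in L^2(Z)$. The algebras of disjoint sets commute. We measure locality around $x$ by
\[
|A|_{x,p}=\|A\|+\sup_{r\ge1}\,r^p\dist\big(A,\fA(D(x,r))\big).
\]
Truncating $\phi_x$ and $\phi_y$ shows that $|a_x^*a_y|_{x,p}\le C_p\la x-y\ra^p$. Moreover, for all $p,q\ge0$,
\begin{equation}\label{loccomm}
|[A,A']|_{x,p}\le C_{p,q}\la x-y\ra^{-q}\,|A|_{x,p+q}\,|A'|_{y,p+q}.
\end{equation}
Indeed, approximating $A$ and $A'$ in disjoint discs bounds $\|[A,A']\|$ by $C\la x-y\ra^{-p-q}$ times the two norms. This handles the radii $r\le2\la x-y\ra$. For larger $r$, use the commutator of the approximants in $D(x,r/2)$ and $D(y,r/2)$.

The next lemma gains two powers of $\eps$ from the translation invariance of $W$.

\begin{lemma}\label{lem:W}
One has $W=\int W_x\,\dd\bg(x)$, where $W_x\ge0$, $\|W_x\|\le C$ and $\dist(W_x,\fA(D(x,r)))\le Ce^{-c'r^2}$. For $f\in C_c^\infty(\C)$,
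\[
N[W,S(f)]=\int G_x\,\dd\bg(x)\qquad\text{with}\qquad|G_x|_{x,p}\le C_p\la\eps x\ra^{-p}\quad\text{for all }p .
\]
The operators $W_x$ and $G_x$ commute with $S(1)$.
\end{lemma}

\begin{proof}
For antisymmetric $\psi$ on $\C^2$, let $\mathsf c(\psi)=2^{-1/2}\iint\overline{\psi(z_1,z_2)}\,a_{z_2}a_{z_1}\dd\bg(z_1)\dd\bg(z_2)$. Then $\mathsf c(\psi)^*\mathsf c(\psi')$ is the sum over pairs of the two-body operator $P_1^{\otimes2}|\psi\ra\la\psi'|P_1^{\otimes2}$. Suppose that $|\psi|$ and $|\psi'|$ are bounded by
\[
\mathsf g_x(z_1,z_2)=e^{-(|z_1-x|^2+|z_2-x|^2)/8}.
\]
Then $\|\mathsf c(\psi)^*\mathsf c(\psi')\|\le C$. Truncating each $\phi_z$ to $D(x,r)$ shows that this operator lies within $Ce^{-c'r^2}$ of $\fA(D(x,r))$.

In the coordinates $z_\pm=(z_1\pm z_2)/\sqrt2$, the space $\cB_1\otimes\cB_1$ is again a product of two copies of $\cB_1$, and
\[
p_\ell=1\otimes|e_\ell\ra\la e_\ell|=2\int|\pi_{x,\ell}\ra\la\pi_{x,\ell}|\,\dd\bg(x),\qquad
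\pi_{x,\ell}=\phi_{\sqrt2x}(z_+)\,e_\ell(z_-),\qquad e_\ell(z)=\frac{z^\ell e^{-|z|^2/2}}{\sqrt{\ell!}} .
\]
Since $|\pi_{x,\ell}|\le C\mathsf g_x^2$, we can take $W_x=2\sum_\ell\mathsf c(\pi_{x,\ell})^*\mathsf c(\pi_{x,\ell})$.

We may assume that $f$ is real. A Toeplitz operator whose symbol depends only on $z_+$ commutes with $p_\ell$. In the commutator with $p_\ell$, we can therefore replace the symbol $f_\eps(z_1)+f_\eps(z_2)$ by
\[
\mathsf r(z_1,z_2)=f_\eps(z_1)+f_\eps(z_2)-2f_\eps\big(\tfrac{z_1+z_2}2\big).
\]
This gives $G_x=2N\sum_\ell\big(\mathsf c(\pi_{x,\ell})^*\mathsf c(\mathsf r\pi_{x,\ell})-\mathsf c(\mathsf r\pi_{x,\ell})^*\mathsf c(\pi_{x,\ell})\big)$. Now $|\mathsf r|\le C\eps^2|z_1-z_2|^2$, and $\mathsf r$ vanishes unless the segment $[z_1,z_2]$ meets the support of $f_\eps$. Thus $N|\mathsf r\pi_{x,\ell}|\le C_p\la\eps x\ra^{-p}\mathsf g_x$, which proves the claim.
\end{proof}

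\subsection{Propagation of locality.}
Let $\tau_t(A)=e^{itW}Ae^{-itW}$. The following bound is proved as for lattice systems \cite{LR,NSY}. We give the argument because our interaction lives in the continuum.

\begin{lemma}\label{lem:LR}
For every $p$, one has $|\tau_t(A)|_{x,p}\le C_p\la t\ra^p|A|_{x,p}$.
\end{lemma}

\begin{proof}
By telescoping the truncations in Lemma~\ref{lem:W}, we write $W_y=\sum_{n\ge1}W_{y,n}$, where $W_{y,n}\in\fA(D(y,n))$ is self-adjoint and $\|W_{y,n}\|\le Ce^{-c'n^2}$. Fix $1\le r\le R$ and $A\in\fA(D(x,r))$. Let $W'\in\fA(D(x,R))$ be the part of $W$ made of the terms with $|y-x|+n\le R$, and let $\tau'_t$ be its evolution. Then $\tau_t'(A)\in\fA(D(x,R))$.

Let $A'\in\fA(D(y,n))$, and let $W''$ collect the terms of $W'$ whose disc meets $D(y,n)$. By the Jacobi identity, $\xi(t)=[\tau'_{-t}(A'),A]$ solves
\[
\xi'=-i[\tau'_{-t}(W''),\xi]+i\big[\tau'_{-t}(A'),[\tau'_{-t}(W''),A]\big].
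\]
The first term preserves the norm. Taking $t\ge0$ for definiteness, we get
\begin{equation}\label{LRineq}
\|[A',\tau'_t(A)]\|\le\|[A',A]\|+2\|A'\|\int_0^t\|[W'',\tau'_s(A)]\|\,\dd s .
\end{equation}
Define
\[
\zeta(t)=\sup\big\{e^{|y-x|-r-2n}\|[A',\tau'_t(A)]\|\;;\ y\in\C,\ n\ge1,\ A'\in\fA(D(y,n)),\ \|A'\|\le1\big\}.
\]
This is bounded in $t$, since the commutator vanishes for $|y-x|\ge n+R$, and $\zeta(0)\le2\|A\|$. The terms $W_{y',n'}$ of $W''$ satisfy $|y'-y|\le n+n'$. So \eqref{LRineq} gives $\zeta(t)\le\zeta(0)+v\int_0^t\zeta$, with
\[
v=C\sup_{n\ge1}\sum_{n'\ge1}(n+n')^2e^{-c'n'^2+3n'-n}<\infty .
\]
Hence $\zeta(t)\le2\|A\|e^{v|t|}$. By Duhamel's formula,
\[
\|\tau_t(A)-\tau'_t(A)\|\le C\|A\|\,|t|\,e^{v|t|+r}\sum_{n\ge1}e^{-c'n^2+2n}\int_{|y-x|>R-n}e^{-|y-x|}\dd\bg(y)
\le C\|A\|e^{(v+1)|t|+r-R/2}.
\]

Now let $A$ be general. If $R\ge4+8(v+1)|t|$, apply the last bound to an approximant of $A$ in $\fA(D(x,R/4))$. This gives $\dist(\tau_t(A),\fA(D(x,R)))\le C_pR^{-p}|A|_{x,p}$. For smaller $R$, use $R^p\|A\|\le C_p\la t\ra^p\|A\|$.
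\end{proof}

Let $\fE$ be the space of \emph{extensive operators} $O=\int O_x\,\dd\bg(x)$, where $x\mapsto O_x$ is measurable, each $O_x$ commutes with $S(1)$, and
\[
|O_x|_{x,p}\le C_p\la\eps x\ra^{-p}\qquad\text{for all }p,\text{ uniformly in }x\text{ and }N .
\]
This space is stable under adjoints, and its elements have norm $O(N)$.

\begin{lemma}\label{lem:E}
Let $O,O'\in\fE$, $f\in C_c^\infty(\C)$, and $g\in C_c^\infty(\C)\cup\{V\}$. The following operators belong to $\fE$:
\begin{itemize}
\item[a)] $S(f)$, $N[W,S(g)]$ and $N\big(iN[S(g),S(f)]-S(\{g,f\})\big)$;
\item[b)] $[O,O']$, $[W,O]$ and $N^{1/2}[S(g),O]$;
\item[c)] $\int k(t)\tau_t(O)\,\dd t$, for any bounded, rapidly decaying function $k$.
\end{itemize}
\end{lemma}

\begin{proof}
The claim for $S(f)$ is clear. The operator $S(|z|^2)$ commutes with $W$, because $p_\ell$ preserves the total degree. So Lemma~\ref{lem:W} applies to $V$ as well as to $C_c^\infty$. The last claim of a) follows from Lemma~\ref{lem:comp}, since $-i(\partial g\bar\partial f-\partial f\bar\partial g)=\{g,f\}$.

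The first two claims of b) follow by integrating \eqref{loccomm} in $y$. For the third, $O_x$ commutes with $S(1)$, so
\[
[S(g),O_x]=\int\big(g_\eps(y)-g_\eps(x)\big)[n_y,O_x]\,\dd\bg(y).
\]
We conclude by \eqref{loccomm} and the bound $|g_\eps(y)-g_\eps(x)|\le C\eps\la\eps x\ra\la x-y\ra^2$. For $g=V$, apply this formula to $\min(V,n)$ and let $n\to\infty$. The commutators converge in norm, which also shows that $O$ preserves the domain of $S(V)$. Finally, c) follows from Lemma~\ref{lem:LR}.
\end{proof}

\subsection{Commutator calculus on the Laughlin space.}
Define the space of \emph{macroscopic averages}
\[
\fM=\{N^{-1}\Pi O\Pi\;;\ O\in\fE\}.
\]
Its elements are uniformly bounded operators on $\cL_N$, and $T(f)\in N\fM$ for $f\in C_c^\infty(\C)$. They preserve the domain of $H_N$, because $\Pi$ commutes with $S(|z|^2)$.

\begin{proposition}\label{prop:calc}
Let $f\in C_c^\infty(\C)$, $g\in C_c^\infty(\C)\cup\{V\}$ and $M,M'\in\fM$. Then
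\begin{gather}
iN[T(g),T(f)]-T(\{g,f\})\in\fM,\label{c1}\\
[T(g),M]\in N^{-1/2}\fM,\qquad[M,M']\in N^{-1}\fM,\label{c2}\\
\|(1-\Pi)S(f)\Pi\|=O(N^{-1/4}).\label{c3}
\end{gather}
\end{proposition}

\begin{proof}
Fix an even real Schwartz function $w$ with $\int w=1$ and $\int w(t)e^{it\lambda}\dd t=0$ for $|\lambda|\ge\kappa$. For $A$ commuting with $S(1)$, set $\widetilde A=\int w(t)\tau_t(A)\,\dd t$. By \eqref{gap},
\[
\widetilde A\,\Pi=\Pi\widetilde A=\Pi A\Pi,\qquad\text{hence}\qquad[\Pi A\Pi,\Pi A'\Pi]=\Pi[\widetilde A,A']\Pi
\]
for any $A'$. If $O\in\fE$, then $\widetilde O\in\fE$. With Lemma~\ref{lem:E}\,b), this proves the second claim of \eqref{c2}.

Since $\int tw(t)\dd t=0$, Taylor's formula in $t$ gives
\[
\widetilde{S(g)}=S(g)+N^{-1}[W,O_g],\qquad
O_g=-\int w(t)\int_0^t(t-s)\,\tau_s\big(N[W,S(g)]\big)\,\dd s\,\dd t\ \in\fE .
\]
For $M=N^{-1}\Pi O\Pi$, we deduce that
\[
[T(g),M]=N^{-1}\Pi[S(g),O]\Pi+N^{-2}\Pi\big[[W,O_g],O\big]\Pi\in N^{-1/2}\fM .
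\]
Similarly,
\[
[T(g),T(f)]=\Pi[S(g),S(f)]\Pi+N^{-1}\Pi\big[S(g),[W,O_f]\big]\Pi .
\]
Because $W\Pi=0$, the Jacobi identity turns the last term into $N^{-1}\Pi[[S(g),W],O_f]\Pi$, which belongs to $N^{-1}\fM$. Together with Lemma~\ref{lem:E}\,a), this proves \eqref{c1}.

For \eqref{c3}, take $f$ real and use \eqref{gap} once more:
\[
2\kappa\|(1-\Pi)S(f)\Pi\|^2\le2\|\Pi S(f)WS(f)\Pi\|=\big\|\Pi[S(f),[W,S(f)]]\Pi\big\| .
\]
The double commutator lies in $N^{-3/2}\fE$, so its norm is $O(N^{-1/2})$.
\end{proof}

\subsection{Law of large numbers.}\label{sec:LLN}
We return to macroscopic units. For a potential $U$, let $E_N(U)$ be the bottom of the spectrum of $T(U)$, and let
\[
\mathcal E(U)=\inf\Big\{\int U\rho\,\dd\bg\;;\ 0\le\rho\le\tfrac1m,\ \int\rho\,\dd\bg=1\Big\}.
\]
We quote \cite[Theorem 2.2]{RY}, whose lower bound comes from \cite{LRY}. Suppose that $U\ge0$ is $C^2$ and tends to infinity, that $U$ and $\nabla U$ grow at most polynomially, and that all level sets of $U$ have measure zero. Then
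\begin{equation}\label{RY}
E_N(U)/N\to\mathcal E(U).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:LLN}]
We first check \eqref{RY} for every $U$ satisfying Assumptions~\ref{ass}\,a). Positivity is obtained by adding a constant. If $U+\eta|z|^2$ has a level set of positive measure, then $\{\nabla U=-2\eta z\}$ has positive measure. These sets are disjoint away from the origin, so this happens for at most countably many $\eta$. As $E_N$ is monotone in the potential and $\eta\mapsto\mathcal E(U+\eta|z|^2)$ is continuous at $0$, \eqref{RY} follows by letting $\eta\to0^\pm$.

For real $h$ and $u\in\R$, the variational principle now gives
\[
u\,N^{-1}\la\Phi_N,T(h)\Phi_N\ra\ge\mathcal E(V+uh)-\mathcal E(V)-o(1).
\]
The unique minimiser for $\mathcal E(V)$ is $\frac1m\mathbf 1_\cD$, and the minimisers for $\mathcal E(V+uh)$ converge weakly to it as $u\to0$. Hence $\mathcal E(V+uh)=\mathcal E(V)+u\varrho(h)+o(u)$. Divide by $u$ and let $u\to0^\pm$.
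\end{proof}

\section{Edge asymptotics}\label{sec:edge}

\subsection{Calculus at low energy.}
All operators in this section act on $\cL_N$. Let $\Lambda=(1+K)^{1/2}$ and
\[
\|A\|_*=\|\Lambda^{-1}A\Lambda^{-1}\|,\qquad\quad A\approx A'\iff\|A-A'\|_*\to0,\qquad\quad\dot A=i[K,A].
\]
The norm $\|\cdot\|_*$ is invariant under $\alpha_t$, and $A\approx0$ implies $\|\Lambda^{-1}A\Psi\|\to0$. We call $A$ \emph{tame} if $\Lambda A\Lambda^{-1}$ and $\Lambda A^*\Lambda^{-1}$ are bounded uniformly in $N$. Multiplication by tame operators, on either side, preserves the relation $\approx$.

\begin{lemma}\label{lem:LLN}
For $h\in C_c^\infty(\C,\R)$, one has $\|(N^{-1}T(h)-\varrho(h))\Lambda^{-1}\|\to0$.
\end{lemma}

\begin{proof}
The operator $Z=N^{-1}T(h)-\varrho(h)$ is self-adjoint and uniformly bounded. If $Z\not\approx0$, then along a subsequence there are unit vectors with $|\la\Phi,Z\Phi\ra|\ge\delta\la\Phi,(1+K)\Phi\ra$, for some $\delta>0$. They satisfy $\la\Phi,K\Phi\ra=O(1)$, which contradicts Proposition~\ref{prop:LLN}. So $Z\approx0$. By \eqref{c1}, $[K,Z]$ is uniformly bounded. Hence so is $\Lambda^2Z\Lambda^{-2}$, and $Z$ is tame by interpolation. Therefore $Z^2\approx0$, which is the claim.
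\end{proof}

An \emph{observable with symbol $f$} is an operator $A=T(f)+M$ with $f\in C_c^\infty(\C)$ and $M\in\fM$. It is \emph{real} if $f$ is real and $M$ is self-adjoint. Every observable is a complex combination of two real ones. By \eqref{c1},
\begin{equation}\label{eom}
i[K,T(f)]\ \text{ is an observable with symbol }\dot f .
\end{equation}
Define the following forms, which only depend on boundary values and ignore locally constant functions:
\[
\sigma(f,g)=\frac1{2\pi m}\oint_{\partial\cD}f\,\dd g=\frac im\sum_j\sum_{k\in\Z}k\,\widehat f_{j,-k}\,\widehat g_{j,k},
\qquad
\cQ(f)=\frac1m\sum_j\sum_{k\ge1}\omega_jk^2|\widehat f_{j,k}|^2 .
\]
Stokes' formula gives $\sigma(f,g)=\varrho(\{f,g\})$. For real $f$, one has $\sigma(f,\dot f)=-2\cQ(f)$.

\begin{proposition}\label{prop:obs}
Let $A,A'$ be observables with symbols $f,g$.
\begin{itemize}
\item[a)] $[A,A']$ is uniformly bounded and $i[A,A']\approx\sigma(f,g)$.
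\item[b)] If $A$ is real, then $e^{isA}$ is tame, locally uniformly in $s\in\R$.
\item[c)] If $A$ is real, then $\limsup\|\dot A\|_*\le\cQ(f)^{1/2}$ and $\|K^{1/2}A\Psi\|^2\to\cQ(f)$.
\end{itemize}
In particular, $\dot A\approx0$ for every observable whose symbol is locally constant on $\partial\cD$.
\end{proposition}

\begin{proof}
By \eqref{c1} and \eqref{c2}, $i[A,A']=N^{-1}T(\{f,g\})+O(N^{-1/2})$ in norm. So a) follows from Lemma~\ref{lem:LLN}.

Let $A=T(f)+M$ be real and put $A''=[A,[K,A]]$. By \eqref{eom} and a), $[A,[K,T(f)]]$ is uniformly bounded. By \eqref{c2}, $[K,M]\in N^{1/2}\fM$, and then $[A,[K,M]]\in\fM$. Thus $\|A''\|\le C$. Taylor's formula reads
\begin{equation}\label{taylor}
0\le e^{-isA}Ke^{isA}=K+s\dot A+\int_0^s(s-r)\,e^{-irA}A''e^{irA}\,\dd r .
\end{equation}
Taking $s=\pm1$ gives $\pm\dot A\le K+C$. Inserting this in \eqref{taylor} gives $e^{-isA}Ke^{isA}\le(1+|s|)K+C(1+s^2)$, which is b).

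For c), by the triangle inequality it suffices to treat $A=T(f)$ and $A=M$ separately. In the first case, \eqref{eom} and a) give $A''=-i[A,\dot A]\approx-\sigma(f,\dot f)=2\cQ(f)$. In the second case, \eqref{c2} gives $\|A''\|=O(N^{-1/2})$. So $A''\approx2q$, where $q=\cQ(f)$ or $q=0$ respectively. The sum rule $\|K^{1/2}A\Psi\|^2=\frac12\la A''\ra$ proves the second claim. By b), $e^{-irA}A''e^{irA}\approx2q$ locally uniformly in $r$. Using \eqref{taylor} at $\pm s$, for fixed $s>0$, we get
\[
\pm\dot A\le s^{-1}K+sq+o(1)(1+K).
\]
Hence $\limsup\|\dot A\|_*\le\max(s^{-1},sq)$, and the infimum over $s$ is $q^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:Weyl}
Let $A,A'$ be observables with symbols $f,g$, with $A$ real.
\begin{itemize}
\item[a)] $[e^{isA},A']\approx s\,\sigma(f,g)\,e^{isA}$, locally uniformly in $s$.
\item[b)] If $A'$ is real, then $e^{iA}e^{iA'}\approx e^{i\sigma(f,g)/2}\,e^{i(A+A')}$.
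\item[c)] If $A'$ is real and $\alpha_t(A)\approx A'$, then $\alpha_t(e^{iA})\approx e^{iA'}$.
\end{itemize}
\end{lemma}

\begin{proof}
All exponentials below are tame. Claim a) follows from
\[
[e^{isA},A']=\int_0^se^{irA}\,i[A,A']\,e^{i(s-r)A}\,\dd r .
\]
For b), the operator $U(s)=e^{-is(A+A')}e^{isA}e^{isA'}$ satisfies
\[
U'(s)=ie^{-is(A+A')}[e^{isA},A']e^{isA'}\approx is\,\sigma(f,g)\,U(s),
\]
so $U(1)\approx e^{i\sigma(f,g)/2}$. For c), use Duhamel's formula
\[
e^{i\alpha_t(A)}-e^{iA'}=i\int_0^1e^{is\alpha_t(A)}\big(\alpha_t(A)-A'\big)e^{i(1-s)A'}\dd s .\qedhere
\]
\end{proof}

\subsection{The edge field.}
Fix a linear extension map $C^\infty(\partial\cD)\to C_c^\infty(\C)$ that commutes with complex conjugation. For $f\in C^\infty(\partial\cD)$, let $F_f$ be the extension of the function equal to
\[
\sum_{k\ne0}\frac{\widehat f_{j,k}}{ik\omega_j}\,e^{ik\theta}\qquad\text{on }\Gamma_j .
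\]
Thus $\dot F_f=f-\widehat f_{j,0}$ on $\Gamma_j$. We define
\begin{equation}\label{defB}
B(f)=i[K,T(F_f)],\qquad\qquad Y(f)=T(f)-B(f).
\end{equation}
In the second formula $f\in C_c^\infty(\C)$, and $B(f)$ is computed from its boundary values.

Both maps are linear, $B(f)^*=B(\bar f)$, and $\la B(f)\ra=0$. By \eqref{eom}, $B(f)$ is an observable whose symbol equals $f$ on $\partial\cD$, up to a locally constant function. So $Y(f)$ is an observable whose symbol is locally constant on $\partial\cD$. For real $f$, Proposition~\ref{prop:obs} gives
\begin{equation}\label{Ystatic}
\alpha_t(Y(f))\approx Y(f),\qquad\|K^{1/2}Y(f)\Psi\|\to0,\qquad[Y(f),A]\approx0\ \text{ for every observable }A .
\end{equation}
We denote by $f^+$ and $f^-$ the parts of the Fourier series of $f$ on $\partial\cD$ with $k>0$ and $k<0$. They are smooth, and $B(f)=B(f^+)+B(f^-)$.

\begin{proposition}\label{prop:B}
For $f,g\in C^\infty(\partial\cD)$ and $t\in\R$,
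\begin{gather}
\dot B(f)\approx B(\dot f),\qquad\alpha_t(B(f))\approx B(f^t),\label{B1}\\
\|B(f^-)\Psi\|\to0,\label{B2}\\
\la B(f)\Psi,B(g)\Psi\ra\to\frac1m\sum_j\sum_{k\ge1}k\,\overline{\widehat f_{j,k}}\;\widehat g_{j,k}.\label{B3}
\end{gather}
\end{proposition}

\begin{proof}
On $\Gamma_j$, the symbol of $B(f)$ and the function $F_{\dot f}$ are both equal to $f-\widehat f_{j,0}$. Proposition~\ref{prop:obs}, applied to $B(f)-T(F_{\dot f})$, gives $\dot B(f)\approx i[K,T(F_{\dot f})]=B(\dot f)$.

Next, for real $f$ we have $B(f)\Psi=iKT(F_f)\Psi$, so
\[
\|B(f)\Psi\|^2\le\|K^{1/2}B(f)\Psi\|\,\|K^{1/2}T(F_f)\Psi\| .
\]
By Proposition~\ref{prop:obs}\,c) and linearity, there is $C$ independent of $f\in C^\infty(\partial\cD)$ such that
\[
\limsup\|B(f)\|_*\le C\|f\|_{L^2(\partial\cD)},\qquad\limsup\|B(f)\Psi\|\le C\|f\|_{H^1(\partial\cD)} .
\]
It therefore suffices to prove the second claim of \eqref{B1}, and \eqref{B2}, for a single Fourier mode. Let $f=e^{ik\theta}$ on $\Gamma_j$ and $f=0$ on the other curves, and put $\lambda=k\omega_j$. Then
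\begin{equation}\label{mode}
\dot B(f)-i\lambda B(f)\approx0 .
\end{equation}
The derivative of $e^{-i\lambda t}\alpha_t(B(f))$ has the same norm $\|\cdot\|_*$ as the left side of \eqref{mode}. This proves \eqref{B1}. Applying \eqref{mode} to $\Psi$ gives
\[
\|\Lambda^{-1}(K-\lambda)B(f)\Psi\|\to0 .
\]
If $k<0$, then $\Lambda^{-1}(K-\lambda)\ge\min(1,|\lambda|)$, because $K\ge0$. This proves \eqref{B2}.

Finally, $\overline{f^+}$ and $\overline{g^+}$ have only negative frequencies. By \eqref{B2}, the left side of \eqref{B3} equals
\[
\big\la[B(\overline{f^+}),B(g^+)]\big\ra+o(1)=-i\sigma(\overline{f^+},g^+)+o(1),
\]
which is the right side.
\end{proof}

\subsection{Szeg\H{o}-type limit theorem.}
The operator $Y(f)$ commutes with the edge field to leading order. This is enough to make the two independent.

\begin{proposition}\label{prop:Gauss}
For $f\in C_c^\infty(\C,\R)$ and $g\in C^\infty(\partial\cD,\R)$,
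\[
\big\la e^{iY(f)}e^{iB(g)}\big\ra=e^{-\Sigma^1(g)/2m}\,\big\la e^{iY(f)}\big\ra+o(1).
\]
\end{proposition}

\begin{proof}
Let $U(s)=e^{iY(f)}e^{isB(g)}$ for $s\in[0,1]$. Since $B(g^+)^*=B(g^-)$, \eqref{B2} shows that $\la U(s)B(g^-)\ra$ and $\la B(g^+)U(s)\ra$ tend to $0$, uniformly in $s$. Therefore, by Lemma~\ref{lem:Weyl}\,a),
\[
\frac{\dd}{\dd s}\la U(s)\ra=i\big\la[U(s),B(g^+)]\big\ra+o(1)=is\,\sigma(g,g^+)\la U(s)\ra+o(1).
\]
As $\sigma(g,g^+)=i\Sigma^1(g)/m$, integrating this equation proves the claim.
\end{proof}

\section{Bulk asymptotics}\label{sec:bulk}

It remains to pass from $T(f)$ to the random variable $\X(f)$.

\begin{proposition}\label{prop:bulk}
For $f\in C_c^\infty(\C,\R)$,
\begin{align*}
\E\big[e^{i\X(f)}\big]&=e^{-\Sigma^2(f)/2m}\big\la e^{iT(f)}\big\ra+o(1),\\
\Var\X(f)&=\Sigma^2(f)/m+\big\|\big(T(f)-\la T(f)\ra\big)\Psi\big\|^2+o(1).
\end{align*}
\end{proposition}

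\begin{proof}
Let $h=\partial f\bar\partial f=\frac14|\nabla f|^2$, so that $\varrho(h)=\Sigma^2(f)/m$. By Lemma~\ref{lem:comp}, uniformly for $s\in[0,1]$,
\[
\frac{\dd}{\dd s}\tp(e^{isf})=i\,\tp(fe^{isf})=\Big(i\,\tp(f)-\frac sN\,\tp(h)\Big)\tp(e^{isf})+O(N^{-2}).
\]
The compression of $e^{is\X(f)}$ to $\bigwedge^N\cB_N$ is the contraction $U(s)=\tp(e^{isf})^{\otimes N}$. By the Leibniz rule,
\[
U'(s)=\Big(iS(f)-\frac sNS(h)\Big)U(s)+O(N^{-1}).
\]
Put $G(s)=e^{-isT(f)}\Pi U(s)\Pi$. By \eqref{c3} and its adjoint,
\[
G'(s)=-s\,e^{-isT(f)}\,\frac{T(h)}N\,\Pi U(s)\Pi+O(N^{-1/4}).
\]
Let $\Phi=e^{-iT(f)}\Psi$. By Proposition~\ref{prop:obs}\,b), the vectors $\Lambda e^{isT(f)}\Phi$ are uniformly bounded. Lemma~\ref{lem:LLN} then gives
\[
\frac{\dd}{\dd s}\la\Phi,G(s)\Psi\ra=-s\varrho(h)\la\Phi,G(s)\Psi\ra+o(1).
\]
Since $\la\Phi,G(0)\Psi\ra=\la e^{iT(f)}\ra$ and $\la\Phi,G(1)\Psi\ra=\E[e^{i\X(f)}]$, the first claim follows.

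For the variance, use the orthogonal decomposition
\[
\big(\X(f)-\E\X(f)\big)\Psi=\big(T(f)-\la T(f)\ra\big)\Psi+(1-\Pi)S(f)\Psi+\big(\X(f)-S(f)\big)\Psi .
\]
The second term tends to $0$ by \eqref{c3}. By Lemma~\ref{lem:comp}, the squared norm of the third is
\[
\Big\la\sum_i\big(\tp(f^2)-\tp(f)^2\big)_i\Big\ra=N^{-1}\la T(h)\ra+O(N^{-1})\to\varrho(h).\qedhere
\]
\end{proof}

\section{Conclusion: Proofs of Theorems~\ref{thm:CLT}, \ref{thm:all} and \ref{thm:dyn}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Define $Y(f)$ by \eqref{defB}. Then $\la Y(f)\ra=\la T(f)\ra=\E\X(f)$, and \eqref{all3} is contained in \eqref{Ystatic}. By Lemma~\ref{lem:Weyl}\,b), $e^{iT(f)}\approx e^{iY(f)}e^{iB(f)}$. So Propositions~\ref{prop:Gauss} and \ref{prop:bulk} give \eqref{all1}.

Let $\Phi=(Y(f)-\la Y(f)\ra)\Psi$, so that $(T(f)-\la T(f)\ra)\Psi=\Phi+B(f)\Psi$. The cross term satisfies
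\begin{equation}\label{cross}
|\la\Phi,B(f)\Psi\ra|=|\la\Phi,KT(F_f)\Psi\ra|\le\|K^{1/2}Y(f)\Psi\|\,\|K^{1/2}T(F_f)\Psi\|\to0 .
\end{equation}
By \eqref{B3}, $\|B(f)\Psi\|^2\to\Sigma^1(f)/m$. With Proposition~\ref{prop:bulk}, this proves \eqref{all2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}]
Keep the notation $\Phi=(Y(f)-\la Y(f)\ra)\Psi$, and note that $\Phi\perp\Psi$. If $\|\Phi\|\to0$, then \eqref{all1}, applied to all multiples of $f$, and \eqref{all2} give \eqref{CLT}. Claim (ii) follows, because
\[
N(E_N'-E_N)\|\Phi\|^2\le\|K^{1/2}\Phi\|^2\to0 .
\]

For (i), the function $e_N(u)=E_N(V+uf)$ is concave and $N\|f\|_\infty$-Lipschitz. For almost every $u$, all the $e_N$ have a second-order Taylor expansion at $u$. The \emph{susceptibility} $\chi_N(u)=-e_N''(u)/2N\ge0$ satisfies
\begin{equation}\label{chi}
\int_I\chi_N(u)\,\dd u\le\|f\|_\infty .
\end{equation}
Fix such a $u$, and let $K$, $\Psi$, $Y$, $B$ and $\Phi$ refer to the potential $V+uf$. For $\xi\perp\Psi$ in the domain of $K$, the trial vector $\Psi+s\xi$ gives, at fixed $N$ and as $s\to0$,
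\[
e_N(u+s)\le e_N(u)+s\la T(f)\ra+s^2\big(N^{-1}\la\xi,K\xi\ra+2\operatorname{Re}\la\xi,T(f)\Psi\ra\big)+O(s^3).
\]
Hence $-N\chi_N(u)\le N^{-1}\la\xi,K\xi\ra+2\operatorname{Re}\la\xi,T(f)\Psi\ra$. Optimising over complex multiples of $\xi$ yields
\[
|\la\xi,T(f)\Psi\ra|\le\chi_N(u)^{1/2}\|K^{1/2}\xi\| .
\]
We take $\xi=\Phi$ and use \eqref{all3} and \eqref{cross}:
\[
\|\Phi\|^2=\la\Phi,T(f)\Psi\ra-\la\Phi,B(f)\Psi\ra\le\big(1+\chi_N(u)^{1/2}\big)\,o(1).
\]
This holds for every sequence of ground states. So, for every $L>0$ and almost every $u\in I$,
\[
\Delta_N(V+uf;f)\,\mathbf 1\{\chi_N(u)\le L\}\to0 .
\]
The function $u\mapsto\Delta_N(V+uf;f)$ is upper semicontinuous, hence measurable. Indeed, $\Sigma(f)$ depends continuously on $u$ and, at fixed $N$, ground states at $u_n\to u$ have a subsequence converging to a ground state at $u$. By dominated convergence and \eqref{chi},
\[
\limsup_{N\to\infty}\operatorname{Leb}\{u\in I\,;\ \Delta_N(V+uf;f)>\delta\}\le\|f\|_\infty/L .
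\]
Letting $L\to\infty$ proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
(i) By \eqref{Ystatic} and \eqref{B1}, $\alpha_{t_l}(T(f_l))\approx Y(f_l)+B(f_l^{t_l})$. Put
\[
f=\sum_lf_l,\qquad g=\sum_lf_l^{t_l},\qquad\Theta=\frac12\sum_{l<l'}\sigma(f_l^{t_l},f_{l'}^{t_{l'}}).
\]
Lemma~\ref{lem:Weyl} gives
\[
\prod_{l=1}^n\alpha_{t_l}\big(e^{iT(f_l)}\big)\approx e^{i\Theta}e^{iY(f)}e^{iB(g)} .
\]
By Proposition~\ref{prop:Gauss}, the expectation is $e^{i\Theta-\Sigma^1(g)/2m}\la e^{iY(f)}\ra+o(1)$. The free field satisfies $i[\varphi(f),\varphi(g)]=\sigma(f,g)$ and $\|\varphi(g)\Omega\|^2=\Sigma^1(g)/m$. So $e^{i\Theta-\Sigma^1(g)/2m}$ is exactly the vacuum expectation in the statement.

(ii) By \eqref{Ystatic}, $K^{1/2}T(f)\Psi=K^{1/2}B(f)\Psi+o(1)$. Moreover $\|\Lambda B(f)\Psi\|=O(1)$, by Proposition~\ref{prop:obs}\,c) and \eqref{B3}. Using \eqref{B1}, we obtain
\[
\int e^{it\lambda}\lambda\,\mathsf S_N(\dd\lambda)=-i\big\la B(f)\Psi,\alpha_t(\dot B(f))\Psi\big\ra+o(1)
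=-i\big\la B(f)\Psi,B(\dot f^{\,t})\Psi\big\ra+o(1).
\]
By \eqref{B3}, this converges to $\frac1m\sum_j\sum_{k\ge1}\omega_jk^2|\widehat f_{j,k}|^2e^{ik\omega_jt}$. We conclude by L\'evy's continuity theorem.

(iii) For $f\in C^\infty(\partial\cD,\R)$, let $\Psi_f=e^{iB(f)}\Psi$ and $\Omega_f=e^{i\varphi(f)}\Omega$. The computation in (i), without the operators $Y$, gives
\[
\la\Psi_f,e^{itK}\Psi_g\ra=\big\la e^{-iB(f)}\alpha_t(e^{iB(g)})\big\ra\to\la\Omega_f,e^{it\mathsf H}\Omega_g\ra .
\]
By L\'evy's theorem and polarisation, the corresponding spectral measures converge weakly. The vectors $\Omega_f$ span a dense subspace of the Fock space. We can thus choose $f_1,\dots,f_d$ such that the projections of the $\Omega_{f_l}$ onto $\ker(\mathsf H-\lambda)$ are linearly independent. The spectrum of $\mathsf H$ is discrete. So, for every small $\eta>0$, the Gram matrix of the vectors $\mathbf 1\{|K-\lambda|<\eta\}\Psi_{f_l}$ converges to an invertible matrix. Hence, for large $N$, the operator $K$ has at least $d$ eigenvalues in $(\lambda-\eta,\lambda+\eta)$.
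\end{proof}

\end{document}
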